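\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\inp}{\mathrm{in}}
\newcommand{\sep}{\mathbf 1}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{open}{Open problem}

\title{Deterministic $k$-Server in Polynomial Time and Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The deterministic competitive ratio of the $k$-server problem is $k$, and the work function algorithm attains it. However, the standard ways of running this algorithm store either a table of exponential size or the entire request history. We show that the optimal ratio can be attained efficiently, up to a constant factor. For every fixed $\eps>0$ we give a deterministic $(2+\eps)k$-competitive algorithm for arbitrary finite metrics whose memory and worst-case time per request are polynomial in the encoding length of the metric. Neither depends on the number of requests.

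The algorithm rests on a compression theorem for the work function. All of its exponentially many values can be maintained within a factor $1+\eps$, deterministically and in polynomial time and space. In particular, the offline optimum has a one-pass streaming approximation scheme.
\end{abstract}

\section{Introduction}

In the \emph{$k$-server problem} \cite{MMS90}, $k$ servers occupy points of a metric space $(M,d)$. Points of $M$ are requested one at a time, and each request must be answered by moving a server to it before the next one is revealed. The cost is the total distance traveled. No deterministic algorithm is better than $k$-competitive on any metric with more than $k$ points \cite{MMS90}. Koutsoupias and Papadimitriou \cite{KP95} proved that the \emph{work function algorithm} (WFA) is $(2k-1)$-competitive, and Coester, Koutsoupias and Zbysi\'nski \cite{CKZ26} recently proved that it is $k$-competitive.

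These results ignore computation. Suppose that $M$ has $n$ points, integer distances and diameter $\Delta$. The work function assigns to each configuration $X$ the least cost $w_t(X)$ of serving the first $t$ requests and ending in $X$. One can tabulate it, but the table is exponential in $k$. One can evaluate it by minimum cost flow \cite{RS22}, but the network grows with $t$. One can also discard the history from time to time (cf.~\cite{Col12}), but the part that is kept then has length polynomial in $\Delta$ rather than in $\log\Delta$. The difficulty is that exponentially many cheap requests may together justify one expensive move.

Coester and Cosson \cite{CC26} drew attention to this issue and studied algorithms that process each request in time polynomial in $n$ and $\log\Delta$. Before their work, the best ratio known in this model for general metrics was exponential in $k$. They obtained ratio $O(\log n\log^2k)$. Since then, Huang \cite{Hua26} has shown that the memoryless Harmonic algorithm is $2k^4$-competitive, and ratio $O(\log^2k)$ has been obtained with a possibly enormous additive constant \cite{OAI26}. All of these algorithms are randomized, and the general derandomization of \cite{BBKTW94} does not preserve efficiency. Efficient deterministic $k$-competitive algorithms are known for special metrics such as trees \cite{CL91}. This leaves the following question.

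\begin{open}\label{op:main}
Is there a deterministic $O(k)$-competitive algorithm for general metrics that spends time polynomial in $n$ and $\log\Delta$ on each request?
\end{open}

\subsection{Our results and techniques}

Our main result is a positive answer.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ there is a deterministic online $k$-server algorithm with cost at most
\[
(2+\eps)k\cdot\OPT+O(k^2\Delta)
\]
on every $n$-point metric with integer distances and diameter $\Delta$. Its preprocessing time, its memory and its worst-case time per request are $(n\log(2\Delta))^{O(1/\eps)}$.
\end{theorem}

The ratio is within a factor $2+\eps$ of what is possible with unlimited computation. The algorithm is WFA run on an approximate work function, and the approximation is our second result.

\begin{theorem}\label{thm:sketch}
Within the same bounds, and with one additional counter of $O(\log(kt\Delta))$ bits, one can deterministically maintain a function $\tilde w_t$ such that
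\[
w_t(X)\le\tilde w_t(X)\le(1+\eps)\,w_t(X)\qquad\text{for all times $t$ and configurations $X$.}
\]
Any value of $\tilde w_t$, as well as its minimum, can be computed within these bounds. In particular, $\OPT$ can be $(1+\eps)$-approximated in one pass.
\end{theorem}

\paragraph{Summaries.}
We replace each request by an \emph{offer}, that is, a prize which a solution may collect or decline. The history is then compressed level by level, in the merge-and-reduce manner of \cite{BS80}. To compress a stretch of history we partition the metric into clusters. The gain available in a cluster is nearly determined by the number of servers in it, a principle that goes back to \cite{CMP08,BBMN15}. We show that the cluster can in fact be replaced by $k$ new points with few offers on them. The summary is thus again an instance of the same problem. The price is a toll on each move between clusters.

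\paragraph{Removing the randomness.}
For a random partition the expected toll is an $\eps$ fraction of the distance moved. A deterministic summary, however, must work for exponentially many solutions at once. We show that the relevant optimal solutions span a linear space of polynomial dimension. Consequently, pairwise independent partitions suffice. Whether a given choice works can be certified by applying the cluster principle a second time, at a coarser scale.

\paragraph{Paying for the errors.}
Each compression may raise the work function at the algorithm's own configuration, and WFA later pays for such a jump. Theorem~\ref{thm:sketch} does not control the sum of the jumps, since the algorithm keeps moving. We charge the jumps at each scale to the offline servers that become distinguishable at that scale. These charges telescope, so no factor for the number of scales is lost.

\medskip
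The exponents in our bounds are large, and we have not tried to reduce them. Our proof does not remove the factor $2$, nor the dependence of the running time on $n$.

\subsection{Organization}
Section~\ref{sec:pre} introduces offers and the random partitions. Section~\ref{sec:cluster} shows how to summarize a cluster, and Section~\ref{sec:block} how to summarize a block of history deterministically. Section~\ref{sec:alg} defines the algorithm and proves both theorems, given a bound on the jumps. That bound is proved in Section~\ref{sec:jumps}.

\section{Preliminaries}\label{sec:pre}

We assume that $k<n$ and that $\eps$ is smaller than a suitable absolute constant, and we prove the theorems with $O(\eps)$ in place of $\eps$. Let $\Lambda$ be the least power of two with
\[
\Lambda\ge (n\log_2(2\Delta))^{c_0/\eps},
\]
where $c_0$ is a large absolute constant. Then $\Lambda$ exceeds each fixed polynomial in $n$, $\log\Delta$ and $1/\eps$ that we will meet. Constants hidden by $O(\cdot)$ are absolute and do not depend on $c_0$.

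A \emph{configuration} is a multiset of $k$ points of $M$, and $d(X,Y)$ is the cost of a cheapest matching between $X$ and $Y$. The work function is initially the distance from the starting configuration. A request $r$ changes it from $w$ to
\[
w^r(X):=\min_{x\in X}\ w(X-x+r)+d(x,r).
\]

\subsection{Offers, seats and matchings}

A \emph{seat} is a new point attached by an edge of some length to a point of $M$, its \emph{base}. A point of $M$ is its own base. We extend $d$ to seats by shortest paths. Partitions of $M$ and all other pseudometrics on $M$ are extended to seats through their bases. Every metric that we use is $d$ plus such a pseudometric. For a partition $P$, let $\sep_P(x,y)$ be $1$ if $x$ and $y$ lie in different clusters and $0$ otherwise. For each cluster $Q$ we fix a point $z_Q\in Q\cap M$.

An \emph{offer} $(r,p)$ consists of a point or seat $r$ and a prize $p\ge0$; equivalently, it is a request that can be rejected at a penalty \cite{BIN14}. A sequence of offers is processed in steps. In step $t$ the servers may move, then the $t$th prize is collected if some server is at its location, and then the servers may move again. Moves in step $t$ are priced by a metric $d_t$, which is $d$ unless stated otherwise. The \emph{gain} of a trajectory is the total prize collected minus the cost of its moves.

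Let $g_\sigma(X,Y)$ be the largest gain of a trajectory on the sequence $\sigma$ from configuration $X$ to configuration $Y$. We write $g^D_\sigma$ when the metric is $D$. If $\sigma$ and $\sigma'$ have no seat in common, we may assume that all servers are in $M$ between them. Hence
\begin{equation}\label{eq:concat}
g_{\sigma\sigma'}(X,Z)=\max_Y\ g_\sigma(X,Y)+g_{\sigma'}(Y,Z).
\end{equation}

Optimal trajectories are optimal bipartite matchings, as in \cite{CKPV91}. There is a row for each server's start and for each offer. There is a column for each offer and for each server's end. We call starts and ends \emph{tokens}. A row is joined to each later column at the cost of the cheapest way to travel between them, and we call such an edge a \emph{move}. The row of an offer is also joined to its own column at the cost of its prize, which means that the offer is declined. The cheapest perfect matching costs the total prize minus the optimal gain. A free start or end is a token whose edges cost zero.

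The following exchange property is the quasiconvexity of \cite{KP95}.

\begin{lemma}\label{lem:exchange}
Let $W(X)$ be the largest gain of a trajectory ending in the multiset $X$.
\begin{enumerate}
\item[(a)] If the start is fixed and $|X|=|Y|$, then for each $y\in Y$ there is $x\in X$ with $W(X)+W(Y)\le W(X-x+y)+W(Y-y+x)$.
\item[(b)] If the start is free and $|X|>|Y|$, then there is $x\in X$ with $W(X)+W(Y)\le W(X-x)+W(Y+x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Superimpose optimal matchings for $X$ and $Y$, with distinct end tokens and with the start tokens for $Y$ among those for $X$. In (a), take the alternating path that begins at $y$. In (b), take one that begins at a surplus start token. The path finishes at an end token $x\in X$. Exchange the two matchings along it.
\end{proof}

Optimal trajectories make few long moves.

\begin{lemma}\label{lem:loops}
Consider an optimal matching for a metric that is the same in all steps. Consider also a run of consecutive offers of total prize at most $p$, during which at most $k$ servers are present and whose seats have length at most $u$. For $\theta\ge4u$, at most $n(k+2p/\theta)$ moves between offers of this run have $d$-length greater than $\theta$.
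\end{lemma}
\begin{proof}
Divide the long moves of each server into consecutive groups of $n$, with fewer than $n$ left over. Among the $n$ tails of a group and its last head, two have the same base. Going directly from one to the other would save at least $\theta-2u\ge\theta/2$. So the server collects at least $\theta/2$ strictly between them, and there are at most $2p/\theta$ groups.
\end{proof}

\subsection{Random partitions}

We use the theorem of Fakcharoenphol, Rao and Talwar \cite{FRT04}, in the deterministic form that they obtain with \cite{CCGGP98}. Given a metric $d'$ on at most $n$ points, one can compute in polynomial time a distribution over $n^{O(1)}$ sequences of partitions $(P_j)_{j\in\mathbb Z}$ such that the clusters of $P_j$ have diameter at most $2^j$ and
\[
\mathbb E\sum_j2^j\sep_{P_j}(x,y)\le O(\log n)\,d'(x,y)\qquad\text{for all }x,y.
\]
Fix a prime $q$ with $\Lambda^{33}\le q\le2\Lambda^{33}$.

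\begin{lemma}\label{lem:part}
For each $\lambda\in\{1,\Lambda,\Lambda^2,\dots\}$ one can compute, in time polynomial in $\Lambda$ and $\log\lambda$, a list $\mathcal L_\lambda$ of $q$ pairs $(P,\rho)$ with the following properties.
\begin{enumerate}
\item[(a)] $\rho\in[\lambda,\lambda\Lambda]$ is an integer, and $P$ partitions $M$ into clusters of diameter at most $\rho$.
\item[(b)] Points at distance at most $\lambda/\Lambda$ lie in the same cluster.
\item[(c)] The average $s_\lambda$ of $\rho\sep_P$ over the list satisfies $s_\lambda\le\eps d$.
\item[(d)] The list has at most $\Lambda/n$ distinct entries.
\end{enumerate}
Moreover, $\sum_\lambda s_\lambda\le5\eps d$.
\end{lemma}
\begin{proof}
Give length zero to all pairs at distance at most $\lambda/\Lambda$, let $d'$ be the resulting shortest path distance, and identify points at $d'$-distance zero. Then $d-\lambda\le d'\le d$. Apply the theorem to $d'$. Choose $j$ uniformly among the $\log_2\Lambda$ integers with $\lambda\le2^j<\lambda\Lambda$, and output $(P_j,2^{j+1})$. This gives (a), (b) and (d), and
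\[
\mathbb E[\rho\sep_P]\le O(\log n/\log\Lambda)\,d\le\eps d/2.
\]
List an outcome of probability $\pi$ exactly $\lfloor2q\pi\rfloor$ times, and keep any $q$ of the entries. This gives (c).

Finally, $s_\lambda(x,y)=0$ unless $\lambda<\Lambda d(x,y)$. Bound the terms for the four largest such $\lambda$ by (c), and each remaining term by $\lambda\Lambda$.
\end{proof}

\section{Summarizing a Cluster}\label{sec:cluster}

In this section we show that the offers in a cluster of diameter $\delta$ can be replaced by offers of prize $\delta$ on $k$ seats. The error is $O(\delta)$ each time a server enters or leaves. It is important that this error has no factor $k$.

\subsection{Only the number of servers matters}

Consider offers with prizes $p_1,\dots,p_N$ in a set $Q$ that has diameter at most $\delta$ in each of the metrics $d_1,\dots,d_N$. When $Q$ is a cluster of a larger instance, an offer outside $Q$ is treated as a step with prize zero. For $0\le j\le k$, let $G_t(j)$ be the largest gain of $j$ servers in $Q$ during the first $t$ steps, with free start and end. Let
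\[
m_t(j):=G_t(j)-G_t(j-1).
\]

A \emph{count sequence} is a vector $J\in\{0,\dots,k\}^N$. Its variation is $\|J\|:=\sum_{t=0}^N|J_{t+1}-J_t|$, where $J_0=J_{N+1}=0$. Let $F(J)$ be the largest gain when there are $J_t$ servers in step $t$. Here, between two steps, the missing servers are inserted at arbitrary locations or the surplus servers are deleted, free of charge. Finally, let
\[
\Val(J):=\sum_{t=1}^N\bigl(G_t(J_t)-G_{t-1}(J_t)\bigr)=\sum_{t=1}^N\sum_{j\le J_t}\bigl(m_t(j)-m_{t-1}(j)\bigr).
\]
Part (b) of the next lemma is a version of an estimate from \cite{CMP08,BBMN15}.

\begin{lemma}\label{lem:table}
\begin{enumerate}
\item[(a)] $0\le G_t(j)-G_{t-1}(j)\le p_t$ and $m_t(j)\ge0$.
\item[(b)] $|F(J)-\Val(J)|\le\delta\|J\|$.
\item[(c)] For $s\le t$ and $i\le j$ we have $-2\delta\le m_t(j)-m_s(j)\le m_t(i)-m_s(i)+4\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is clear. Let $W_t(X)$ be the largest gain in the first $t$ steps with free start and end $X$. We claim that for $|X|=j$ and every $x\in X$,
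\begin{equation}\label{eq:marginal}
|W_t(X)-W_t(X-x)-m_t(j)|\le\delta.
\end{equation}
Apply Lemma~\ref{lem:exchange}(b) to $X$ and a maximizer of size $j-1$. This gives $x'\in X$ with $W_t(X)\le W_t(X-x')+m_t(j)$. Apply it also to a maximizer of size $j$ and $X-x$. This gives a point $y$ with $W_t(X-x+y)\ge W_t(X-x)+m_t(j)$. Replacing one point changes $W_t$ by at most $\delta$, so \eqref{eq:marginal} follows.

For (b), perform insertions and deletions one at a time. Suppose that $t$ steps have been completed and that $j$ servers are present. Compare the best gain so far among trajectories ending in $X$ with
\[
W_t(X)-G_t(j)+\sum_{s\le t}\bigl(G_s(J_s)-G_{s-1}(J_s)\bigr).
\]
Both are zero initially. A step applies the same dynamic programming update to both functions of $X$, so it does not increase their uniform distance. By \eqref{eq:marginal}, an insertion or deletion increases this distance by at most $\delta$. After the last deletion the two values are $F(J)$ and $\Val(J)$.

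For (c), let $W'(X)$ be the largest gain in steps $s+1,\dots,t$ with start $X$ and free end. Let $m'(j)$ be the analogue of $m_t(j)$ for these steps alone. It is non-negative, and by Lemma~\ref{lem:exchange}(b) it is non-increasing in $j$. By reversal of time, $W'$ and $m'$ also satisfy \eqref{eq:marginal}. Since $G_t(j)=\max_{|X|=j}W_s(X)+W'(X)$, we get $|m_t(j)-m_s(j)-m'(j)|\le2\delta$. This implies both inequalities.
\end{proof}

Now let $P$ be a partition whose clusters, including their seats, have diameter at most $\delta$ in every step. Let $f$ be a trajectory from $X$ to $Y$ that makes $\nu$ moves between clusters, which we call \emph{crossings}. Let $J^Q_t$ be the number of its servers in $Q$ at the $t$th offer. Note that $\sum_Q\|J^Q\|\le2(\nu+k)$. Define
\[
V(f):=\sum_{Q\in P}\Val_Q(J^Q)-(\text{cost of the crossings of }f).
\]

\begin{lemma}\label{lem:paste}
The gain of $f$ is at most $V(f)+O(\delta)(\nu+k)$. Some trajectory from $X$ to $Y$ has gain at least $V(f)-O(\delta)(\nu+k)$.
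\end{lemma}
\begin{proof}
By Lemma~\ref{lem:table}(b) we may replace $\Val_Q$ by $F_Q$. The restriction of $f$ to $Q$ is feasible for $F_Q(J^Q)$, except that between two offers one server may leave while another enters. Replace each such pair by a move inside $Q$, at cost at most $\delta$. This proves the first statement.

For the second, follow an optimal solution for $F_Q(J^Q)$ in each cluster, and make the same crossings as $f$. Before a crossing, send some server of the cluster to its tail. Before each offer, and at the end, put the misplaced servers in position. This takes $O(\nu+k)$ additional moves inside clusters.
\end{proof}

\subsection{Replacing clusters by seats}

Let $\sigma$ be a sequence of offers with prizes at most $\delta$. Let $P$ be a partition whose clusters, including the seats of $\sigma$, have $d$-diameter at most $\delta$. We define a new sequence $\sigma/P$.

For each cluster $Q$ and each $j\le k$, create a fresh seat $(Q,j)$ with base $z_Q$ and length $12\delta$. Compute $m_t(j)$ for $Q$ in the metric $d$, and put
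\[
a_t(j):=\delta\cdot\max\Bigl\{0,\ \Bigl\lfloor\max_{s\le t}m_s(j)/\delta\Bigr\rfloor-2\Bigr\}.
\]
By Lemma~\ref{lem:table}(a) and (c),
\begin{equation}\label{eq:round}
m_t(j)-3\delta\le a_t(j)\le m_t(j)\qquad\text{and}\qquad a_t(j)-a_{t-1}(j)\in\{0,\delta\}.
\end{equation}
For $t=1,2,\dots$, step $t$ of $\sigma$ \emph{produces} one offer of prize $\delta$ at each seat $(Q,j)$ for which $a_t(j)>a_{t-1}(j)$. These offers form $\sigma/P$. A step produces offers only for the cluster that contains its own offer. Since $\sum_ja_N(j)\le G_N(k)$, the total prize does not increase.

\begin{lemma}\label{lem:seats}
There is an absolute constant $\kappa_0$ such that the following holds for all configurations $X,Y$.
\begin{enumerate}
\item[(a)] $g_{\sigma/P}(X,Y)\le g_\sigma(X,Y)$.
\item[(b)] If $D-d$ is a pseudometric on $M$ that vanishes within clusters, then
\[
g^D_{\sigma/P}(X,Y)\ge g_\sigma^{D+\kappa_0\delta\sep_P}(X,Y)-O(k\delta).
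\]
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with (b). Take a trajectory on $\sigma$ with $\nu$ crossings and count sequences $J^Q$. On $\sigma/P$, occupy the seats $(Q,1),\dots,(Q,J^Q_t)$ during the offers produced by step $t$. By \eqref{eq:round} this collects at least $\sum_Q(\Val_Q(J^Q)-3\delta\|J^Q\|)$. Route each crossing between the points $z_Q$ of its two clusters. The total movement is then at most the $D$-cost of the crossings plus $O(\delta)(\nu+k)$. By the first part of Lemma~\ref{lem:paste}, the gain in the metric $D$ has dropped by $O(\delta)(\nu+k)$. This proves (b).

For (a), take a trajectory on $\sigma/P$. Credit each collected offer to the server that has been on its seat the longest. The offers credited to one visit of a seat are then consecutive among the offers at that seat. Let $\nu$ be the number of visits that are credited with some offer. Consider such a visit of $(Q,j)$, and let its first and last offers be produced by steps $s\le t$. By \eqref{eq:round} it collects at most $m_t(j)-m_s(j)+4\delta$. We say that it \emph{occupies} the seat in steps $s+1,\dots,t$. These intervals are disjoint for visits of the same seat, and also for visits by the same server.

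Fix $Q$, and let $\nu_Q$ of the $\nu$ visits be to its seats. Let $S_t\subseteq\{1,\dots,k\}$ be the set of its seats occupied in step $t$, and let $J_t:=|S_t|$. Then $\|J\|\le2\nu_Q$, and the prize collected at these seats is at most
\begin{equation}\label{eq:occupied}
\sum_t\sum_{j\in S_t}\bigl(m_t(j)-m_{t-1}(j)\bigr)+4\delta\nu_Q.
\end{equation}
If $S_t$ were always $\{1,\dots,J_t\}$, the double sum would be $\Val_Q(J)$. In general, let $S$ evolve by at most $2\nu_Q$ single insertions and deletions. Maintain a bijection between the elements $j\in S$ with $j>|S|$ and the indices $i\notin S$ with $i\le|S|$. An insertion or deletion changes the status of at most two indices, so the bijection can be repaired by creating at most two new pairs. A pair $(j,i)$ has $i<j$ and lasts for an interval of steps. By Lemma~\ref{lem:table}(c), replacing $j$ by $i$ on this interval loses at most $4\delta$. Hence \eqref{eq:occupied} is at most
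\[
\Val_Q(J)+20\delta\nu_Q\le F_Q(J)+22\delta\nu_Q.
\]

Now project the trajectory to $M$, which saves at least $24\delta\nu$. The servers that occupied seats of $Q$ in step $t$ are now at $z_Q$. Let them follow an optimal solution for $F_Q(J)$, with inserted servers coming from $z_Q$ and deleted servers returning there. This is possible because servers are interchangeable, and it costs an additional $\delta\|J\|\le2\delta\nu_Q$. Doing so for every $Q$ gives a trajectory on $\sigma$ with at least the original gain.
\end{proof}

\section{Summarizing a Block}\label{sec:block}

In this section we compress a sequence of unit offers $(r_1,1),(r_2,1),\dots$ at points of $M$. We call their indices \emph{ticks}.

\subsection{The construction}

Let $R_\ell:=\Lambda^{40\ell}$. A \emph{block} of level $\ell\ge0$ is an interval of ticks of the form $(iR_\ell,(i+1)R_\ell]$. For $\ell\ge1$ it has $\Lambda^{40}$ \emph{children} of level $\ell-1$. Each block $B$ of level $\ell$ will have a \emph{summary} $\sigma(B)$ with the following properties.
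\begin{itemize}
\item It is a sequence of at most $\Lambda^{40}$ offers, of total prize at most $R_\ell$.
\item Its seats occur in no other summary.
\item Each offer has a \emph{stamp} $\tau\in B$ and lies within distance $R_\ell$ of $r_\tau$. The stamps are non-decreasing.
\end{itemize}
In particular, its seats have length at most $R_\ell$. The \emph{input} $\inp(B)$ is the concatenation of the summaries of the children of $B$.

A block is \emph{uniform} if all its ticks are at the same point $r$. Its summary is the single offer $(r,R_\ell)$, stamped with its last tick. This covers level $0$. At higher levels, the summary and the input of a uniform block have the same optimal gains in every metric.

Let $B$ be a non-uniform block of level $\ell$. Whenever the level is fixed we write $u:=R_{\ell-1}$ and $R:=R_\ell=u\Lambda^{40}$. We use the following lists.
\begin{center}
\begin{tabular}{l|l|l|l|l}
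List & $\lambda$ & Range of $\rho$ & Never separates distances up to & Used for\\
\hline
Low & $u$ & $[u,u\Lambda]$ & $u/\Lambda$ & Section~\ref{sec:jumps}\\
Fine & $u\Lambda^4$ & $[u\Lambda^4,u\Lambda^5]$ & $u\Lambda^3$ & Compressing\\
Coarse & $u\Lambda^{36}$ & $[u\Lambda^{36},u\Lambda^{37}]$ & $u\Lambda^{35}$ & Certifying
\end{tabular}
\end{center}
Write $s^{\rm f}_\ell$ and $s^{\rm c}_\ell$ for the pseudometrics $s_\lambda$ of the fine and coarse lists.

Cut $\inp(B)$ into $\Lambda^{33}$ \emph{pieces} $\sigma_1,\sigma_2,\dots$, each made of the summaries of $\Lambda^7$ children. A \emph{seed} is a pair $\omega=(a,b)\in\mathbb Z_q^2$. It assigns to piece $i$ the entry $(P_i,\rho_i)$ with index $a+bi\bmod q$ in the fine list. For a uniformly random seed these entries are uniform and pairwise independent. The summary given by the seed is
\[
\sigma(B):=(\sigma_1/P_1)(\sigma_2/P_2)\cdots,
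\]
where piece $i$ uses $\delta=2\rho_i$. Each new offer inherits the stamp of the offer that produced it. The new prizes are at least $u$, and each new offer is within distance $O(u\Lambda^5)$ of its producer. So the three properties hold. By Lemma~\ref{lem:seats}(a) and \eqref{eq:concat}, every seed satisfies
\begin{equation}\label{eq:dominate}
g_{\sigma(B)}\le g_{\inp(B)}.
\end{equation}

For a bound in the other direction we must restrict the seed. Let $\kappa\ge2\kappa_0$ be a large absolute constant. Let $(P',\rho')$ be an entry of the coarse list and let $Q\in P'$. Consider the offers of $\inp(B)$ in $Q$ under two pricings:
\begin{itemize}
\item the \emph{average} pricing $d+\kappa s^{\rm f}_\ell$, which defines $F^*_Q$ and $\Val^*_Q$;
\item the \emph{seeded} pricing, equal to $d+\kappa\rho_i\sep_{P_i}$ during piece $i$, which defines $F^\omega_Q$ and $\Val^\omega_Q$.
\end{itemize}
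In both, $Q$ has diameter at most $2\rho'$. We call $\omega$ \emph{good} if for all such $(P',\rho')$ and $Q$, and all count sequences $J$,
\begin{equation}\label{eq:good}
\Val^\omega_Q(J)\ge\Val^*_Q(J)-6\rho'\|J\|-R/\Lambda^2.
\end{equation}
This can be tested in time $\Lambda^{O(1)}$. Each number $G_t(j)$ is given by a matching problem, and the worst $J$ is then found by dynamic programming over the pairs $(t,J_t)$.

\subsection{Good seeds lose little}

The tolls of all later levels are collected in the metrics
\[
D_\ell:=d+\kappa\sum_{i>\ell}(s^{\rm f}_i+s^{\rm c}_i).
\]
By Lemma~\ref{lem:part}, $d\le D_\ell\le(1+O(\eps))d$. Also, $D_\ell=d$ within the fine and coarse clusters of level $\ell$.

\begin{lemma}\label{lem:level}
If the seed is good, then $g^{D_\ell}_{\sigma(B)}\ge g^{D_{\ell-1}}_{\inp(B)}-O(R/\Lambda)$.
\end{lemma}
\begin{proof}
Let $f$ be a trajectory on $\inp(B)$ from $X$ to $Y$ with gain $\gamma$ in the metric $D_{\ell-1}$. Choose a coarse entry $(P',\rho')$ for which $\rho'\nu$ is at most the $s^{\rm c}_\ell$-length of $f$, where $\nu$ is the number of crossings. Then $f$ has gain at least $\gamma+\kappa\rho'\nu$ in the metric $D_\ell+\kappa s^{\rm f}_\ell$.

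Apply the first part of Lemma~\ref{lem:paste} in this metric. Then apply \eqref{eq:good} to each cluster. Finally, apply the second part of Lemma~\ref{lem:paste} with the metric $D_\ell+\kappa\rho_i\sep_{P_i}$ during piece $i$. The change of metric alters the cost of a crossing by at most $\kappa u\Lambda^5\le\rho'$. We obtain a trajectory from $X$ to $Y$ whose gain in the new metrics is at least
\[
\gamma+\kappa\rho'\nu-O(\rho')(\nu+k)-nR/\Lambda^2.
\]
The hidden constant does not depend on $\kappa$. So for large $\kappa$ this is at least $\gamma-O(R/\Lambda)$. Now apply Lemma~\ref{lem:seats}(b) to each piece. The additional loss is $\Lambda^{33}\cdot O(ku\Lambda^5)=O(R/\Lambda)$.
\end{proof}

\subsection{Most seeds are good}

Pairwise independence is too weak for a union bound over all count sequences. The next lemma reduces the number of events to a polynomial. It views optimal matchings as leading terms of determinants, as is common for valuated matroids \cite{DW92} and as is done for work functions in \cite{CKZ26}.

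\begin{lemma}\label{lem:span}
Consider a bipartite graph with edge costs, rows $A\mathbin{\dot\cup}S$ and columns $A'\mathbin{\dot\cup}S'$, such that $A$ can be perfectly matched to $A'$. For each $Z\subseteq S$ and $Z'\subseteq S'$, take the cheapest perfect matching between $A\cup Z$ and $A'\cup Z'$ if there is one, breaking ties lexicographically. The incidence vectors of these matchings span a space of dimension at most $|S||S'|+1$.
\end{lemma}
\begin{proof}
Form the matrix with a separate indeterminate for each edge and zeros elsewhere. Let $p_{Z,Z'}$ be its minor on $A\cup Z$ and $A'\cup Z'$. Up to sign, $p_{Z,Z'}$ is $p_{\emptyset,\emptyset}\ne0$ times a minor of the Schur complement of the block $A\times A'$. The Schur complement has $|S||S'|$ entries. Hence at most $|S||S'|+1$ of these polynomials can be algebraically independent.

Order the monomials by cost and then lexicographically. This order is compatible with multiplication, and the exponent of the least monomial of $p_{Z,Z'}$ is the incidence vector of the chosen matching. Suppose that some of these vectors are linearly independent. Then distinct products of powers of the corresponding polynomials have distinct least monomials, so the polynomials are algebraically independent.
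\end{proof}

\begin{lemma}\label{lem:good}
At least half of the seeds are good.
\end{lemma}
\begin{proof}
Group the pieces into $\Lambda^4$ equally long consecutive \emph{cells}. Each cell has total prize at most $u\Lambda^{36}$. Call a count sequence \emph{flat} if it is constant on each cell. We show that for at least half of the seeds,
\begin{equation}\label{eq:flat}
F^\omega_Q(J)\ge F^*_Q(J)-R/\Lambda^2\qquad\text{for all coarse clusters $Q$ and all flat $J$.}
\end{equation}
This implies \eqref{eq:good}. Indeed, make an arbitrary $J$ flat by using its first value in each cell throughout that cell. This does not increase $\|J\|$, and it affects at most $\|J\|$ cells. By Lemma~\ref{lem:table}(a), it changes each of $\Val^\omega_Q$ and $\Val^*_Q$ by at most $\rho'\|J\|$. By Lemma~\ref{lem:table}(b), passing between $\Val$ and $F$ costs at most $2\rho'\|J\|$ on each side.

Fix $Q$. Put $k$ free start tokens and $k$ free end tokens at each cell boundary, so that there are at most $\Lambda^5$ of each kind. For flat $J$, the value $F^*_Q(J)$ is given by the matching problem on the offers in $Q$ and a subset of these tokens. By Lemma~\ref{lem:span}, the optimal matchings $\chi_J$ span a space of dimension at most $2\Lambda^{10}$. Choose among them a basis of largest volume (a barycentric spanner \cite{AK08}). By Cramer's rule, each $\chi_J$ is a combination of the basis with coefficients in $[-1,1]$.

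Define a linear function $e_\omega$ on incidence vectors. A move $x\to y$ between two offers, with $y$ in piece $i$, has coefficient
\[
\kappa\bigl(\rho_i\sep_{P_i}(x,y)-s^{\rm f}_\ell(x,y)\bigr),
\]
and all other edges have coefficient zero. Making each move just before its head is offered shows that $F^\omega_Q(J)\ge F^*_Q(J)-e_\omega(\chi_J)$.

For a random seed, the contributions of the pieces to $e_\omega(\chi_J)$ are pairwise independent and have mean zero. Moves of length at most $u\Lambda^3$ contribute nothing. By Lemma~\ref{lem:loops}, at most $k+n(k+2\Lambda^4)=O(\Lambda^5)$ longer moves have their head in a given piece. So each piece contributes $O(u\Lambda^{10})$ in absolute value, and
\[
\mathbb E|e_\omega(\chi_J)|\le\Lambda^{33/2}\cdot O(u\Lambda^{10}).
\]
There are at most $\Lambda$ distinct coarse clusters, and hence at most $2\Lambda^{11}$ basis vectors altogether. The sum of $|e_\omega|$ over all of them has expectation $O(u\Lambda^{37.5})$. By Markov's inequality it is at most $u\Lambda^{38}=R/\Lambda^2$ for at least half of the seeds. These seeds satisfy \eqref{eq:flat}.
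\end{proof}

\section{The Algorithm}\label{sec:alg}

\subsection{Definition and running time}

The algorithm works in phases. A phase starts with no ticks, in the current configuration $C_0$. After $\tau$ ticks, the \emph{history} $H_\tau$ is the concatenation of the summaries of the maximal blocks contained in $\{1,\dots,\tau\}$. For configurations $X$ and points $z\in M$, define
\[
v_\tau(X):=\tau-g_{H_\tau}(C_0,X),\qquad h_\tau(z):=\min_X\Bigl(v_\tau(X)-\sum_{x\in X}d(x,z)\Bigr).
\]
The function $v_\tau$ is our approximate work function. It is non-negative and $1$-Lipschitz, and $h_\tau$ is $k$-Lipschitz.

Suppose that a request $r$ arrives after $\tau$ ticks, when the algorithm is in configuration $C$.
\begin{enumerate}
\item Serve $r$ with a server $x\in C$ that minimizes $v_\tau(C-x+r)+d(x,r)$.
\item Compute the integer
\[
p:=\min_{Y\ni r}\Bigl(v_\tau(Y)-\sum_{y\in Y}d(y,r)\Bigr)-h_\tau(r)\in[0,2\Delta].
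\]
\item Append $p$ ticks at $r$. After each tick, go through the blocks that end with it in order of increasing level, and replace the input of each by its summary. For a non-uniform block, use the good seed that minimizes the resulting value of $v$ at the algorithm's current configuration.
\item If the phase now has at least $k^2\Delta/\eps$ ticks, start a new phase.
\end{enumerate}
Neither appending a tick nor, by \eqref{eq:dominate}, a replacement can decrease $v$. So $v_\tau$ and $h_\tau$ are non-decreasing in $\tau$. The \emph{jump} of a block is the increase of $v$ at the algorithm's current configuration caused by its replacement. Uniform blocks have jump zero.

A phase has at most $k^2\Delta/\eps+2\Delta$ ticks. The highest level $L$ of a completed block therefore satisfies $kL/\Lambda\le\eps$, and the history has at most $(L+1)\Lambda^{80}$ offers. Steps 1 and 2 are matching problems on the history. In step 2, an unconstrained end token is reached from location $y$ at cost $\min_{x\in M}(d(y,x)-d(x,r))$.

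Step 3 need not be executed tick by tick, because the summary of a uniform block can be written down directly. A non-uniform block completed in step 3 must contain the first of the $p$ new ticks. So there is at most one per level, and for each we try all $q^2$ seeds. All numbers are multiples of $1/q$ with polynomially many bits. The memory and the time per request are thus $\Lambda^{O(1)}=(n\log(2\Delta))^{O(1/\eps)}$.

\subsection{The cost of a phase}

Consider a phase, possibly unfinished, with $T$ ticks. The next two lemmas adapt the extended cost method \cite{CL92} and the duality argument of \cite{KP95,Kou99}.

\begin{lemma}\label{lem:request}
In the notation of steps 1--3, we have $v_{\tau+p}\ge v_\tau^r$ and $h_{\tau+p}(r)\ge h_\tau(r)+p$. The cost of the algorithm in the phase is at most $T$ plus the sum of all jumps.
\end{lemma}
\begin{proof}
Write $v=v_\tau$, and let $Y\ni r$ attain the minimum in step 2. For any $X$, Lemma~\ref{lem:exchange}(a) gives $x\in X$ with
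\[
v(X)+v(Y)\ge v(X-x+r)+v(Y-r+x).
\]
By the definitions of $h_\tau(r)$ and $p$, we have $v(Y-r+x)\ge v(Y)-p+d(x,r)$. Hence $v^r\le v+p$. Appending $p$ ticks without any replacement would therefore give the function $\min\{v+p,v^r\}=v^r$, and replacements only increase it. This proves the first inequality. The second follows, because the minimum of $v^r(X)-\sum_{x\in X}d(x,r)$ is the minimum in step 2.

If the algorithm moves from $C$ to $C'$, it pays
\[
v^r(C)-v(C')\le p+v_\tau(C)-v_\tau(C').
\]
A tick at $r\in C'$ does not change the value at $C'$. So $v_{\tau+p}(C')-v_\tau(C')$ is the sum of the jumps during this request. Sum over the requests, and use $v_0(C_0)=0$ and $v_T\ge0$.
\end{proof}

Fix an \emph{offline solution} that starts in $C_0$, serves the requests of the phase and ends in a configuration $X$. Let $c$ be its cost. Let $U_\tau$ be its configuration at the request that created tick $\tau$, and let $U_0:=C_0$. Thus $r_\tau\in U_\tau$. Put
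\[
\partial h_\tau:=h_\tau-h_{\tau-1}\ge0,\qquad A:=\sum_{\tau=1}^T\sum_{x\in U_\tau}\partial h_\tau(x).
\]

\begin{lemma}\label{lem:phase}
We have $v_T(X)\le(1+O(\eps))c$ and $T\le A\le(2+O(\eps))kc+k^2\Delta$. Moreover, $A=O(kc)$.
\end{lemma}
\begin{proof}
The offline solution collects every tick, so its gain in the metric $D_0$ is at least $T-(1+O(\eps))c$. Apply Lemma~\ref{lem:level} to all completed blocks, from the lowest level upwards. Using \eqref{eq:concat} and $D_\ell\ge d$, we get
\begin{equation}\label{eq:vT}
v_T(X),\ v_T(U_T)\le(1+O(\eps))c+O(LT/\Lambda)\le(1+O(\eps))c+O(\eps T/k).
\end{equation}

Lemma~\ref{lem:request} gives $T\le A$. Let $\mathrm{cl}(U):=\sum_{x\in U}\sum_{y\in U}d(x,y)$. Then $\sum_{x\in C_0}h_0(x)=-\mathrm{cl}(C_0)$ and $\sum_{x\in U_T}h_T(x)\le kv_T(U_T)-\mathrm{cl}(U_T)$. Summing along the path of each offline server, and using that $h_\tau$ is $k$-Lipschitz, we obtain
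\[
A\le kv_T(U_T)+kc+\mathrm{cl}(C_0)-\mathrm{cl}(U_T)\le kv_T(U_T)+kc+\min\{k^2\Delta,2kc\}.
\]
With \eqref{eq:vT} this gives $T\le A\le O(kc)+O(\eps T)$, and so $T=O(kc)$. Substituting this back proves all the claims.
\end{proof}

The remaining ingredient is proved in Section~\ref{sec:jumps}.

\begin{lemma}\label{lem:jumps}
The sum of all jumps in the phase is $O(\eps kc)$.
\end{lemma}

\subsection{Putting it together}

Fix any solution for the whole request sequence, and let $c^*$ be its cost in a given phase. For an additional $2k\Delta$ we can make it start and end the phase in any configurations we like. So the lemmas above apply with $c\le c^*+2k\Delta$. In a finished phase we have $k^2\Delta/\eps\le T=O(kc)$, and hence $k\Delta=O(\eps c^*)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:request}, \ref{lem:phase} and \ref{lem:jumps}, the algorithm pays at most $(2+O(\eps))kc^*+O(k^2\Delta)$ in a phase. In every finished phase the second term is $O(\eps kc^*)$. Summing over the phases proves the theorem.
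\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
Whenever a phase ends with the algorithm in configuration $C$, add $v_T(C)$ to a counter. Let $\tilde w$ be the counter plus the current function $v$. Its values and its minimum are given by matching problems.

A restart does not decrease $\tilde w$, since $v_T(C)+d(C,X)\ge v_T(X)$. The update $w\mapsto w^r$ is monotone, so Lemma~\ref{lem:request} gives $\tilde w_t\ge w_t$ by induction.

For the upper bound, take a solution that attains $w_t(X)$. By Lemma~\ref{lem:phase}, each finished phase adds at most $(1+O(\eps))c^*$ to the counter. The current phase contributes at most $(1+O(\eps))(c^*+k\Delta)$. The term $k\Delta$ is absent if this is the first phase, and otherwise it is absorbed by the previous one.
\end{proof}

\section{Bounding the Jumps}\label{sec:jumps}

In this section we prove Lemma~\ref{lem:jumps}. We keep the notation of Section~\ref{sec:alg} and assume $L\ge1$, since otherwise there are no jumps.

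\subsection{From jumps to medium moves}

Let $B$ be a completed non-uniform block of level $\ell$, and consider the history just before $\inp(B)$ is replaced. Let $f_B$ be an optimal matching on this history from $C_0$ to the algorithm's current configuration. A move of $f_B$ is \emph{medium} if it joins two offers of $\inp(B)$ and has length in $(u\Lambda^3,u\Lambda^{34}]$. Let $\mathrm{med}(B)$ be the total length of the medium moves.

\begin{lemma}\label{lem:medium}
The jump of $B$ is $O(\eps\cdot\mathrm{med}(B)+R/\Lambda)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:seats}(b) with $D=d$ to the part of $f_B$ in each piece. Averaged over all seeds, the increase at the current configuration is at most $O(R/\Lambda)$ plus $\kappa$ times the $s^{\rm f}_\ell$-length of $f_B$ on $\inp(B)$.

Moves of length at most $u\Lambda^3$ contribute nothing to this length. Medium moves contribute at most $\eps\cdot\mathrm{med}(B)$. By Lemma~\ref{lem:loops} there are at most $2k+n(k+2\Lambda^6)$ other moves, counting the first and last move of each server. Each of them contributes at most $u\Lambda^5$, for a total of $O(R/\Lambda)$.

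The increase is non-negative for every seed, and at least half of the seeds are good. So the best good seed achieves at most twice the average.
\end{proof}

\subsection{Movement near a point}

Next we show that an optimal trajectory can move much near a point $z$ only while $h(z)$ grows. It does not matter where the trajectory ends.

\begin{lemma}\label{lem:local}
Let $I\subseteq B$ be an interval of ticks, let $z\in M$ and let $\rho\ge u$. Consider the moves of $f_B$ between offers of $\inp(B)$ that have stamps in $I$ and lie within distance $\rho$ of $z$. Their total length is $O\bigl(\sum_{\tau\in I}\partial h_\tau(z)+k\rho\bigr)$.
\end{lemma}
\begin{proof}
Let $(a,b]$ be the union of the children of $B$ that meet $I$. Call the offers in their summaries \emph{new}, and call the earlier offers and the start tokens \emph{old}. The old offers form the history $H_a$.

Introduce $k$ \emph{far} end tokens, reached from location $y$ at cost $\psi(y):=\min_{x\in M}(d(y,x)-d(x,z))$. Let $E_a$ be the cost of the cheapest matching with far tokens on the old offers. Let $E_b$ be the same for the old and new offers together. The new offers have total prize at most $b-a$. Ignoring those of the last child shows that $E_b-E_a\le h_{b-u}(z)+u-h_a(z)$. Moreover, $H_{\min I-1}$ extends $H_a$, so $h_{\min I-1}(z)\le h_a(z)+u$. Since $b-u<\max I$, we get
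\begin{equation}\label{eq:Eab}
E_b-E_a\le\sum_{\tau\in I}\partial h_\tau(z)+2u.
\end{equation}

\emph{Reduced costs.} Take an optimal dual solution for $E_a$. It consists of numbers $\alpha$ on rows and $\beta$ on columns with $\sum\beta-\sum\alpha=E_a$, such that every edge has non-negative \emph{reduced cost}, defined as its cost plus $\alpha$ of its row minus $\beta$ of its column. The far tokens are identical, so they have the same $\beta$, and we normalize it to zero. Thus an old row at location $y$ has $\alpha\ge-\psi(y)$.

For a new offer at location $x$, put $\alpha=\beta=d(z,x)$. For an ordinary end token at $x\in M$, put $\beta=d(z,x)$. All reduced costs remain non-negative. For new rows this follows from the triangle inequality. For an old row at $y$ it follows from $-\psi(y)\ge d(z,x)-d(y,x)$, which holds for $x\in M$ and hence for every seat $x\ne y$. An optimal matching $f^*$ for $E_b$ has total reduced cost $E_b-E_a$.

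\emph{An exchange.} Let $f$ be the restriction of $f_B$ to the old and new offers, with each server ending at the base of its last location. Later summaries use different seats, so $f$ is optimal for these end tokens. \emph{Mark} the moves of $f$ whose head is a new offer within distance $\rho$ of $z$.

The union of $f$ and $f^*$ consists of alternating cycles, including common edges, and $k$ alternating paths. On a cycle, the reduced cost of $f$ is at most that of $f^*$, by the optimality of $f$. Each path runs from an end token $x$ of $f$ to a far token. If it contains a marked move, let $y\to r$ be the one farthest from $x$. Modify $f$ by using the edges of $f^*$ between $x$ and $r$, and the edge $y\to x$. The reduced cost of $y\to x$ exceeds that of $y\to r$ by at most
\[
d(r,x)+d(z,r)-d(z,x)\le2\rho.
\]
By the optimality of $f$, the other marked moves on the path have total reduced cost at most that of $f^*$ on the path plus $2\rho$. Altogether, apart from at most $k$ exceptions, the marked moves have total reduced cost at most $E_b-E_a+2k\rho$.

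\emph{Back to lengths.} Let $\varphi:=\min\{d(z,\cdot),\rho\}$, and consider the moves $y\to x$ of $f$ whose head is a new offer. If such a move is unmarked, then $\varphi(y)-\varphi(x)\le0$. If it is marked, then
\[
\min\{d(y,x),\rho\}+\varphi(y)-\varphi(x)
\]
is at most $2\rho$. When $y$ is new, it is also at most the reduced cost of the move. At most $k$ of these moves have an old tail, and the terms $\varphi(y)-\varphi(x)$ sum to at least $-k\rho$. Hence the sum of $\min\{d(y,x),\rho\}$ over the marked moves is at most $E_b-E_a+7k\rho$. The moves in the statement are marked and have length at most $2\rho$, so \eqref{eq:Eab} finishes the proof.
\end{proof}

\subsection{Charging to the offline servers}

Applying Lemma~\ref{lem:local} around every offline server at every level would lose a factor $L$. Instead we apply it only where several offline servers are close at one scale and apart at the scale below.

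For $\ell=1,\dots,L$, choose $(P_{2\ell-1},\rho_{2\ell-1})$ from the low list and $(P_{2\ell},\rho_{2\ell})$ from the coarse list of level $\ell$. From now on $P_i$ and $\rho_i$ denote these choices. By Lemma~\ref{lem:part}(a) and (b), each $P_i$ refines $P_{i+1}$. Let $N_i$ be the number of offline moves that cross $P_i$, where an offline move is the displacement of one server from $U_{\tau-1}$ to $U_\tau$. By averaging over each list, we can ensure that $\sum_i\rho_iN_i\le5\eps c$. For $i<2L$ put
\[
\mu_i:=(\text{length of the offline moves that cross $P_i$ but not $P_{i+1}$})+\rho_iN_i+\rho_{i+1}(N_{i+1}+k).
\]
We have $k\sum_i\rho_i=O(kT/\Lambda^3)=O(c)$, and therefore $\sum_i\mu_i=O(c)$. Define
\[
A_i:=\sum_{\tau=1}^T\ \sum_{Q\in P_i:\ Q\cap U_\tau\ne\emptyset}\partial h_\tau(z_Q)\ \ge0.
\]

Let $(y_\tau)_{\tau\in I}$ be a path in $M$ of length $\xi$, indexed by an interval of ticks. Since $h_\tau$ is $k$-Lipschitz, summation by parts gives for every $z\in M$
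\begin{equation}\label{eq:parts}
\Bigl|\sum_{\tau\in I}\partial h_\tau(y_\tau)-\sum_{\tau\in I}\partial h_\tau(z)\Bigr|\le2k\bigl(d(z,y_{\min I})+\xi\bigr).
\end{equation}
Apply this to the path of each offline server, and to the same path rounded to the points $z_Q$ with $Q\in P_1$. It yields
\begin{equation}\label{eq:A1}
A_1\le A+O(k)(c+\rho_1N_1+k\rho_1)=O(kc).
\end{equation}

Fix $i<2L$. The \emph{rounded position} of an offline server is the point $z_{Q'}$ of its cluster $Q'\in P_i$. An \emph{epoch} of a cluster $Q\in P_{i+1}$ is a maximal interval of ticks during which the set of offline servers in $Q$ is constant and non-empty. There are at most $k+2N_{i+1}$ epochs in total, and the total rounded movement inside epochs is $O(\mu_i)$. In each epoch, fix one of its servers as the \emph{leader}.

A tick of an epoch is \emph{split} if the servers of the epoch do not all have the same rounded position. A \emph{split interval} $I$ is a maximal interval of split ticks within an epoch. Let $z_I$ be the rounded position of the leader at the start of $I$. Let $\rho_I$ be $\rho_i$ plus the largest distance from $z_I$ to a server of the epoch during $I$. Put
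\[
\Gamma_i:=\sum_I\sum_{\tau\in I}\partial h_\tau(z_I),
\]
where $I$ ranges over the split intervals of all epochs.

\begin{claim}\label{cl:split}
$\sum_I\rho_I=O(\mu_i)$ and $\Gamma_i\le A_i-A_{i+1}+O(k\mu_i)$.
\end{claim}
\begin{proof}
We always have $\rho_I\le2\rho_{i+1}$, which accounts for the intervals that start with their epoch. Any other $I$ is opened by a move that crosses $P_i$, before which all rounded positions in the epoch agree. So $\rho_I$ is at most $2\rho_i$ plus twice the rounded movement into and during $I$. This proves the first bound.

In each epoch we also maintain a \emph{deputy}. At a split tick, if there is no deputy yet or the deputy has the leader's rounded position, appoint a server with a different rounded position. The rounded distance between the leader and a new deputy shrinks to zero before the next appointment. The sum of these distances over the epoch is therefore at most its rounded movement plus $\rho_{i+1}$. Consequently, the paths traced by the deputy's rounded position within the split intervals have total length $O(\mu_i)$.

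The sum $A_i$ contains a term for the leader at every tick of an epoch, and a different term for the deputy at every split tick. Its other terms are non-negative. By \eqref{eq:parts} with $z=z_Q$, the leaders' terms sum to at least $A_{i+1}-O(k\mu_i)$. By \eqref{eq:parts} with $z=z_I$, the deputies' terms sum to at least $\Gamma_i-O(k\mu_i)$.
\end{proof}

\begin{claim}\label{cl:medium}
For $i=2\ell-1$, the sum of $\mathrm{med}(B)$ over the non-uniform blocks of level $\ell$ is $O(\Gamma_i+k\mu_i+T/\Lambda)$.
\end{claim}
\begin{proof}
Consider a medium move whose endpoints have stamps $s\le t$. Its length differs from $d(r_s,r_t)$ by at most $2u$. So it suffices to bound the sum of the distances $d(r_s,r_t)$, and we have $4\rho_i\le d(r_s,r_t)\le u\Lambda^{35}$. In particular, $r_s$ and $r_t$ lie in the same cluster $Q\in P_{i+1}$. Since $r_s\in U_s$ and $r_t\in U_t$, both $s$ and $t$ belong to epochs of $Q$.

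Say that the move \emph{spans} the ticks in $(s,t]$. Stamps are non-decreasing, so each tick is spanned by at most $k$ medium moves of level $\ell$. There are three cases.

\emph{The stamps lie in different epochs of $Q$.} Then the move spans the first tick of an epoch, and $d(r_s,r_t)\le\rho_{i+1}$. These moves contribute $O(k\mu_i)$.

\emph{The stamps lie in one epoch, but not in one split interval.} Then $d(r_s,r_t)$ is at most $e_s+e_t$ plus the leader's rounded movement in $(s,t]$, where $e_\tau$ is the distance from $r_\tau$ to the leader's rounded position. If $\tau\in\{s,t\}$ is not split, then $e_\tau\le\rho_i\le d(r_s,r_t)/4$, and this term can be absorbed. If $\tau$ lies in a split interval $I$, then $e_\tau\le2\rho_I$, and the move spans either the first tick of $I$ or the tick after $I$. By Claim~\ref{cl:split}, these moves contribute $O(k\mu_i)$.

\emph{The stamps lie in one split interval $I$.} Since $u\le\rho_i$, both endpoints of the move are within distance $\rho_I$ of $z_I$. By Lemma~\ref{lem:local}, the moves belonging to a given $I$ and a given block $B$ contribute $O(\sum_{\tau\in I\cap B}\partial h_\tau(z_I)+k\rho_I)$. The first terms sum to $O(\Gamma_i)$. The terms $k\rho_I$ for which $I$ starts in $B$ sum to $O(k\mu_i)$. At most $k$ split intervals meet $B$ and start before it, and they contribute $O(k^2\rho_{i+1})=O(R/\Lambda)$. There are at most $T/R$ blocks, so the claim follows.
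\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:jumps}]
Sum the second bound of Claim~\ref{cl:split} over all $i<2L$. The terms $A_i$ telescope, and \eqref{eq:A1} gives $\sum_i\Gamma_i=O(kc)$. Each $\Gamma_i$ is non-negative. By Claim~\ref{cl:medium} and Lemma~\ref{lem:medium}, the sum of all jumps is therefore $O(\eps kc+LT/\Lambda)$. Since $L/\Lambda\le\eps$ and $T=O(kc)$, this is $O(\eps kc)$.
\end{proof}

\end{document}
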